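# Deterministic Hermite normal form in subcubic time, and integer determinants in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that computes the Hermite normal form of a nonsingular $n\times n$ integer matrix with $d$-bit entries in $\tilde O(n^{2.589}d)$ bit operations. With classical matrix multiplication it takes $\tilde O(n^3d)$. The previous algorithms of cubic or lower cost are randomized, and the best deterministic bound was $\tilde O(n^{\omega+1}d)$. We also compute the determinant deterministically in $\tilde O(n^\omega d)$ bit operations, which matches the best randomized bound up to logarithmic factors.

## 1. Introduction

Let $A\in\mathbb Z^{n\times n}$ be nonzero, with $n\ge2$. Let $\|A\|$ be the largest absolute value of an entry, and put $d=\lceil\log_2(2n\|A\|)\rceil$. Costs are counted in bit operations, with fast integer arithmetic, and $\tilde O$ hides powers of $\log(nd)$. If $A$ is nonsingular, its *Hermite form* is the unique upper triangular matrix $H$ with the same row lattice, positive diagonal, and $0\le H_{ij}<H_{jj}$ for $i<j$.

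For $x\geq0$, let $\omega(x)$ be any exponent such that an integer matrix product with dimensions $m,m,\lceil m^x\rceil$, in any order, and $b$-bit entries costs $m^{\omega(x)}b$ up to logarithmic factors. Thus $\omega(x)\ge\max(2,1+x)$. We write $\omega=\omega(1)$ and take $2<\omega\le3$. Any number above the corresponding algebraic exponent in characteristic zero qualifies. By recent results of OpenAI [12] and Uznański [13], for every $\varepsilon>0$ we may take

$$\omega=\tfrac94+\varepsilon,\qquad \omega(x)=2+\varepsilon\quad(x\le\tfrac12),\qquad \omega(x)=1+x+\tfrac1{4x}+\varepsilon\quad(x\ge1).\tag{1}$$

### Previous results

**Hermite form.** Birmpilis, Labahn and Storjohann [1] gave a Las Vegas algorithm of cost $\tilde O(n^3d)$. They asked for exponent $\omega$ and for a deterministic algorithm. Labahn and Storjohann [3] have since reached $\tilde O(n^\omega d)$, again with a Las Vegas algorithm. To my knowledge, the best deterministic bound is still $\tilde O(n^{\omega+1}d)$, due to Storjohann and Labahn [4].

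**Determinant.** Storjohann [6] gave a Las Vegas algorithm of cost $\tilde O(n^\omega d)$. Reuter [7], building on Klein and Reuter [8], obtained the deterministic bound $\tilde O(n^{\omega(2)}d)$ and asked whether randomization is needed for exponent $\omega$.

With (1), these deterministic exponents are about $3.25$ and $3.125$. Neither can fall below $3$, whatever the cost of matrix multiplication.

### New results

**Theorem 1.** Fix $0\le\kappa\le1/\omega$, and let
$$\gamma=\max\{\omega,\ \omega(1+\kappa),\ 1-\kappa+\omega(\kappa)\}.$$
The Hermite form of a nonsingular $A\in\mathbb Z^{n\times n}$ can be computed deterministically in $\tilde O(n^\gamma d)$ bit operations. In particular:

1. Using (1), every $\gamma>(13-\sqrt7)/4=2.5885\ldots$ is attainable.
2. Using only square multiplication with exponent $\omega$, we can take $\gamma=3-(3-\omega)^2/(4-\omega)$. This equals $3$ for classical multiplication and is less than $3$ whenever $\omega<3$.

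**Theorem 2.** The determinant of $A\in\mathbb Z^{n\times n}$ can be computed deterministically in $\tilde O(n^\omega d)$ bit operations.

Theorem 1 removes the randomness from the $\tilde O(n^3d)$ bound of [1] and lowers its exponent. It does not reach the randomized exponent $\omega$ of [3]. Theorem 2 answers Reuter's question.

### Methods

Theorem 2 adapts Villard's recent division-free algorithm [9], which uses $O(n^\omega)$ ring operations. Run directly over $\mathbb Z$, its last stage handles about $n^2$ integers of up to about $nd$ bits, so the bit cost is cubic. We precondition $A$ so that the integer $2$ can replace Villard's homotopy variable.

For Theorem 1, we adjoin the unit vectors $e_n,\dots,e_1$ to the row lattice in turn, in the spirit of [8]. We compute $A^{-1}$ modulo $1$, up to a unit factor, to only about $n^\kappa d$ bits. The main new ingredient, Lemma 6, makes this precision sufficient to decide whether a generator has small order modulo the generators already adjoined. Generators of small order are handled in blocks. Each generator of large order accounts for a large factor of the determinant, so there are few of them. A second pass recovers $H$ from left to right using dual vectors, following the duality idea of [1].

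## 2. Tools

We use standard quasi-linear algorithms for integer and polynomial arithmetic, gcds, continued fractions, radix conversion and remainder trees [14]. We also use Newton iteration, and fast matrix inversion and LUP factorization over prime fields. Matrix products modulo an integer are computed over $\mathbb Z$ and then reduced.

We need three further known results. All three algorithms are deterministic.

**Fact A** (reduced 2-massagers [2]). For nonsingular $A$, one can compute in time $\tilde O(n^\omega d)$ a permutation matrix $P$, a diagonal matrix $S$ of powers of $2$, and a unit upper triangular integer matrix $T$, such that $|T_{ij}|\le S_{jj}$ and $APTS^{-1}$ is integral with odd determinant.

**Fact B** ([5, Chapter 7]). Given a $t\times t'$ matrix $M$ over $\mathbb Z/q$ with $t\le t'\le2t$, one can compute in time $\tilde O(t^\omega\log 2q)$ invertible matrices $U,V$ such that $UMV$ is in Smith form. Its diagonal entries form a chain of divisors of $q$, with $0$ represented by $q$.

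**Fact C** ([11]; see also [3, Section 2.3]). Suppose $O(t)$ vectors with $O(\log 2q)$-bit entries generate a lattice $\Lambda$ with $q\mathbb Z^t\subseteq\Lambda\subseteq\mathbb Z^t$. Then the basis of $\Lambda$ in Hermite form can be computed in time $\tilde O(t^\omega\log 2q)$.

To *cut* a vector with $O(pd)$-bit entries means to expand it in base $2^d$, giving $O(p)$ vectors with $d$-bit entries. This is the usual partial linearization. By Hadamard's inequality, $|\det A|\le2^{nd}$, and $\|A^{-1}\|\le2^{nd}$ when $A$ is nonsingular.

## 3. The determinant: proof of Theorem 2

### Preconditioning

Apply Fact A and form $A_1=APTS^{-1}$. Since $\det S\le2^{nd}$, cutting the columns of $T$ gives $O(n)$ vectors, so forming $A_1$ costs $\tilde O(n^\omega d)$. Moreover $\|A_1\|\le n\|A\|$.

If $A$ might be singular, run the algorithm of Fact A for its allotted time. Then check the shape and size of the output, the integrality of $A_1$, and its invertibility modulo $2$. These checks succeed exactly when $A$ is nonsingular. If they fail, return $0$.

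Pad $A_1$ with an identity block so that $n$ is a power of two. Let $\Sigma$ be the cyclic shift that sends the $j$th unit column to the $(j+1)$st. Over $\mathbb F_2$, factor $\Sigma A_1^{-1}=T_1T_2P'$, where $T_1,T_2$ are unit triangular and $P'$ is a permutation matrix. Lift the three factors to $0/1$ matrices and put $F=T_1T_2P'A_1$. Then
$$F\equiv\Sigma\pmod2,\qquad \log\|F\|=O(d),$$
and $\det A=\det P\,\det P'\,\det S\,\det F$. It remains to compute $\det F$.

### Doubling

The projections and the doubling scheme below are those of [9]. For $s=1,2,4,\dots,n$, put $m=n/s$. Let $U$ consist of rows $s,2s,\dots,n$ of $I_n$, and let $V$ consist of columns $1,s+1,\dots,n-s+1$. Define the $m\times m$ integer matrices
$$\Gamma_i=UF^iV\qquad(i\geq0).$$
On entering level $s$, we know $\Gamma_0,\dots,\Gamma_{2s-1}$ exactly. For $s=1$ these are $I$ and $F$.

Let $\sigma$ be the least power of two with $2^\sigma>2(n\|F\|)^{4s}$. Then $\sigma=O(sd)$. At level $s$ we work modulo $2^\sigma$.

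For $0\le i\le2s-2$, the matrix $U\Sigma^iV$ is $I_m$ if $i=s-1$ and is zero otherwise. Hence the block Hankel matrix $\mathcal H=(\Gamma_{i+j})_{0\le i,j<s}$ is the block reversal matrix modulo $2$. We have $\mathcal H=\mathcal O\mathcal C$, where
$$\mathcal O=\begin{pmatrix}U\\ UF\\ \vdots\\ UF^{s-1}\end{pmatrix},\qquad \mathcal C=\begin{pmatrix}V&FV&\cdots&F^{s-1}V\end{pmatrix}.$$
All three matrices are $n\times n$, so all three are invertible modulo $2^\sigma$.

Put $D_s=I_m$, and solve
$$\sum_{j=0}^s\Gamma_{i+j}D_j=0\qquad(0\le i<s)\tag{2}$$
for the $m\times m$ matrices $D_0,\dots,D_{s-1}$. The coefficient matrix of this system is $\mathcal H$.

To solve $\mathcal Hx=r$ modulo $2^\tau$, proceed recursively. If $\tau=1$, reverse the blocks of $r$. Otherwise find a solution $x_0$ modulo $2^{\tau/2}$, solve
$$\mathcal Hx_1\equiv(r-\mathcal Hx_0)/2^{\tau/2}\pmod{2^{\tau/2}},$$
and return $x_0+2^{\tau/2}x_1$. The product $\mathcal Hx_0$ is needed only modulo $2^\tau$. It is part of a product of $m\times m$ polynomial matrices of degree $O(s)$, so it costs $\tilde O(m^\omega s\tau)$. Thus solving (2) costs $\tilde O(m^\omega s\sigma)$.

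Since $\mathcal O$ is invertible, (2) implies
$$\sum_{j=0}^sF^jVD_j=0.\tag{3}$$
Therefore (2) holds for every $i\ge0$. Put $Q(x)=\sum_jD_jx^{s-j}$. Then
$$N(x)=\Big(\sum_{i\ge0}\Gamma_ix^i\Big)Q(x)$$
has degree less than $s$, and we can compute it from the known terms.

As $Q(0)=I$, Newton iteration gives $NQ^{-1}$ modulo $x^{4s}$ in time $\tilde O(m^\omega s\sigma)$. We obtain $\Gamma_0,\dots,\Gamma_{4s-1}$ modulo $2^\sigma$. Since $\|\Gamma_i\|\le(n\|F\|)^i$, this determines them over $\mathbb Z$. The matrices needed at level $2s$ are submatrices of these.

At level $s=n$, equation (3) says that $\mathcal C^{-1}F\mathcal C$ is the companion matrix of $\sum_jD_jx^j$. Thus $\det F\equiv(-1)^nD_0\pmod{2^\sigma}$, which determines $\det F$.

Each level costs $\tilde O((n/s)^\omega s^2d)\subseteq\tilde O(n^\omega d)$, and there are $O(\log n)$ levels. ∎

## 4. Computing in the quotient group

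From now on $A$ is nonsingular, $L$ is its row lattice, and
$$\Delta=|\det A|,\qquad G=\mathbb Z^{1\times n}/L,\qquad k=\lceil n^\kappa\rceil.$$
We identify rows with their classes in $G$. For integer vectors, $\equiv$ means congruence modulo $L$ for rows and modulo $A\mathbb Z^n$ for columns. Both quotient groups have order $\Delta$.

Put
$$\mathsf M(w)=\min\Big\{\Big(1+\frac wk\Big)n^{\omega(\kappa)},\ \Big(1+\frac w{nk}\Big)n^{\omega(1+\kappa)}\Big\}.$$
Multiplying an $O(n)\times O(n)$ matrix by $O(w)$ vectors, all with $\tilde O(d)$-bit entries, costs $\tilde O(\mathsf M(w)d)$.

Compute $\Delta$ by Theorem 2. One of the first $nd+1$ primes does not divide $\Delta$, and a sieve and a remainder tree find it in time $\tilde O(nd)$. Let $X$ be the least power of this prime with $X\ge2^{2d+1}$. Then $X\geq8n^2\|A\|$ and $\log X=O(d)$. When a negative power of $X$ acts on a residue class, it is interpreted modulo $\Delta$.

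All lengths and precisions requested below are $O(nd)$ bits, with absolute constants. Let $\lambda$ be a sufficiently large constant multiple of $n$, and compute an integer $u$ with $uX^\lambda\equiv1\pmod\Delta$. Define
$$\Theta=uA^{-1}\bmod1,\qquad \langle g,y\rangle=g\Theta y\in\mathbb Q/\mathbb Z.$$
This pairing depends only on the classes of the row $g$ and the column $y$.

**Lemma 3.** After a precomputation of cost $\tilde O(n^\omega d)$, the following holds. Let $y_1,\dots,y_t$ be integer columns, where $y_i$ has $O(p_id)$-bit entries and $1\le p_i=O(n)$. Put $w=\sum p_i$. In time $\tilde O(\mathsf M(w)d)$ we can compute:

- (a) each $\Theta y_i$ modulo $1$, to a prescribed precision of $O(p_id)$ bits;
- (b) integer columns $z_{i,a}\equiv2^{ad}uy_i$ with $\|z_{i,a}\|\le2^d$, for $0\le a<p_i$.

The same holds for rows.

*Proof.* The row version follows by transposition. The precomputation is high-order lifting [6], in the double-plus-one form of Pauderis and Storjohann [10].

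**Residues.** Let $C=A^{-1}\bmod X$. Define
$$R_0=(I-AC)/X,\qquad C_j=CR_j^2\bmod X,\qquad R_{j+1}=(R_j^2-AC_j)/X.$$
These are integer matrices. With $m_j=2^{j+1}-1$, we claim that there are integer matrices $D_j$ such that
$$I=AD_j+X^{m_j}R_j,\qquad\|D_j\|\le2X^{m_j}.\tag{4}$$
For $j=0$ take $D_0=C$. If (4) holds for $j$, then $\|R_j\|\le3n\|A\|$. Set
$$D_{j+1}=D_j+X^{m_j}D_jR_j+X^{2m_j}C_j.$$
Substitution gives the identity for $j+1$, and the norm bound follows from $X\ge8n^2\|A\|$. We compute the $O(\log n)$ matrices $R_j$ with $m_j\le\lambda$. The $D_j$ are never computed.

By (4), $R_jy\equiv X^{-m_j}y$. Every integer $a\in[0,\lambda]$ is a sum of numbers $m_j$, each used at most twice. So we can multiply each of $O(w)$ columns with $\tilde O(d)$-bit entries by its own $X^{-a}$, up to congruence, using $O(\log n)$ matrix products. This costs $\tilde O(\mathsf M(w)d)$ and adds $O(d\log n)$ bits to the entries.

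**One low-precision matrix.** Take the least $j$ with $m_j\ge n$. By (4), the matrix $W=A^{-1}R_j$ satisfies $\|W\|\le3$. For $r=O(\log n)$, compute $W_r=W\bmod X^r$, with entries in $[0,X^r)$, by inverting $A$ modulo $X^r$.

Put $f=m_j+r$. The integer matrix $(R_j-AW_r)/X^r$ is columnwise congruent to $X^{-f}I$. Multiplying it by $A^{-1}$ gives $(W-W_r)/X^r$. Hence the real matrix $\Phi=-W_r/X^r$ approximates $X^{\lambda-f}\Theta$ modulo $1$ with error at most $3/X^r$.

**Part (a).** Consider $y=y_i$. Choose $p=O(p_i)$ so that $\|y\|<X^p$ and $4/X^p$ is below the required error. Expand $y$ in base $X$, multiply its digit vector at position $a$ by $X^{a-p}$, and add the results. This gives a column congruent to $X^{-p}y$.

Since $\lambda\ge f+2p$, a second such multiplication gives columns
$$y^{(a)}\equiv X^{a+f-\lambda}y\qquad(0\le a\le p)$$
with $O(d\log n)$-bit entries. For a suitable $r=O(\log n)$, the vector $\phi_a=\Phi y^{(a)}\bmod1\in[0,1)^n$ lies within $1/(8X)$ of a real representative $\theta_a$ of $X^a\Theta y$.

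The vector $c_a=X\theta_a-\theta_{a+1}$ is integral, and we obtain it by rounding $X\phi_a-\phi_{a+1}$. Now
$$\theta_0=\sum_{a<p}\frac{c_a}{X^{a+1}}+\frac{\theta_p}{X^p},\qquad\|\theta_p\|\le2.$$
Converting the sum to binary gives the approximation. Over all $i$, we have handled $O(w)$ columns.

**Part (b).** Compute $\Theta y_i$ to $(p_i+3)d$ bits. For each $a<p_i$, read from its binary expansion a vector $\phi\in[0,1)^n$ with $O(d)$-bit entries that lies within $2^{-2d}$ of a representative $\theta$ of $2^{ad}\Theta y_i$. Then $A\theta$ is integral, is congruent to $2^{ad}uy_i$, and has norm at most $2n\|A\|\le2^d$. We obtain it by rounding $A\phi$. ∎

A *small update* of a matrix adds to it the product of an integer column and an integer row, both of norm at most $2^d$. Suppose $N_i$ is an integer row with $\|N_i\|<2^{p_id}$, and cut it as $N_i=\sum_a2^{ad}N_{i,a}$. Then, column by column,
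$$\sum_i uy_iN_i\equiv\sum_{i,a}z_{i,a}N_{i,a}.\tag{5}$$
Thus $w$ small updates add the left side to a matrix, up to congruence.

The next lemma is an instance of the standard divide-and-conquer method for online products.

**Lemma 4.** Let $E_1,\dots,E_n$ be given rows of length $n$, with binary entries of $O(kd)$ bits. Let $Y$ be an $n\times O(n)$ integer matrix with $O(d)$-bit entries. Consider $O(n)$ operations arriving online, each of which is a small update of $Y$ or a query for the current value of $E_jY$. Suppose the queried index starts at $1$ and increases by $0$ or $1$ from each query to the next. Then all operations can be performed in total time $\tilde O(n^{\omega(1+\kappa)}d)$.

*Proof.* Pad the number of operations to a power of two. A run of $m$ operations that starts at current index $j$ can query only $E_j,\dots,E_{j+m}$. We process such a run recursively, given the products of these rows with the value of $Y$ at the start of the run. The products for the initial call cost $\tilde O(\mathsf M(nk)d)$, and a run of length one costs $\tilde O(nkd)$.

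For $m>1$, process the first half of the run. Its updates sum to $ZN$, where $Z$ has at most $m/2$ columns. Add $(E_iZ)N$ to each stored product, and then process the second half.

After cutting the $E_i$, this addition requires two matrix products with dimensions $O(n),O(m),O(mk)$ and $O(d)$-bit entries. Each splits into $O((n/m)(k/m^\kappa))$ products with dimensions $m,m,\lceil m^{1+\kappa}\rceil$. The $O(n/m)$ runs of length $m$ therefore cost
$$\tilde O\big(n^2k\,m^{\omega(1+\kappa)-2-\kappa}d\big)\subseteq\tilde O(n^{\omega(1+\kappa)}d),$$
because $m=O(n)$ and $\omega(1+\kappa)\ge2+\kappa$. There are $O(\log n)$ values of $m$. ∎

## 5. Testing subgroup membership at low precision

For $x\in\mathbb R/\mathbb Z$, let $|x|$ be its distance to zero. A family $Y$ of integer columns is a **$\delta$-test** for a subgroup $K\le G$ if:

- (i) $\langle g,y\rangle=0$ for all $g\in K$ and $y\in Y$;
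- (ii) every $g\in G$ with $|\langle g,y\rangle|<\delta$ for all $y\in Y$ belongs to $K$.

This property depends only on the congruence classes of the columns.

**Lemma 5.** The columns of $I_n$ form a $2^{-d}$-test for the zero subgroup.

*Proof.* Property (i) is immediate. For (ii), write $ugA^{-1}=v+\epsilon$ with $v$ integral and $\|\epsilon\|<2^{-d}$. The row $\epsilon A=ug-vA$ is integral and has norm less than $1$, so it is zero. Thus $ug\in L$. Since $\gcd(u,\Delta)=1$, we have $g\in L$. ∎

Ordinary elimination can halve our bound on $\delta$ each time a generator is adjoined. The redundant column $nsz$ in the next lemma prevents this loss.

**Lemma 6.** Let $Y$ be a $\delta$-test for $K$, with $\delta\le1/(2n)$. Let $b\in G$, an integer $s\ge1$ and a column $z$ satisfy
$$sb\in K,\qquad\langle K,z\rangle=0,\qquad\langle b,z\rangle=1/s.$$
For $y\in Y$, write $\langle b,y\rangle=x_y/s$ with $x_y$ an integer in $[0,s)$. Then
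$$Y'=\{y-x_yz:y\in Y\}\cup\{sz,\ nsz\}$$
is a $\delta'$-test for $K+\mathbb Zb$, where $\delta'=\delta/(1+1/n)$.

*Proof.* The integers $x_y$ exist because $sb\in K$. Every member of $Y'$ pairs to zero with $K$ and with $b$, which proves (i).

Suppose $|\langle g,y'\rangle|<\delta'$ for all $y'\in Y'$. Represent $\langle g,sz\rangle$ by a real number $\epsilon$ with $|\epsilon|<\delta'$. Since $n|\epsilon|<1/2$, we have
$$n|\epsilon|=|\langle g,nsz\rangle|<\delta'.$$
There is an integer $a$ with $\langle g,z\rangle=(a+\epsilon)/s$. Put $g'=g-ab$, so that $\langle g',z\rangle=\epsilon/s$. For $y\in Y$,
$$|\langle g',y\rangle|=\big|\langle g,y-x_yz\rangle+x_y\epsilon/s\big|<\delta'+\delta'/n=\delta.$$
Hence $g'\in K$, which proves (ii). ∎

We start from Lemma 5 and apply Lemma 6 exactly $n$ times. Since $(1+1/n)^n<4$, every family that arises is a $\delta_0$-test with $\delta_0=2^{-d-2}$. Each has at most $3n$ columns.

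**Lemma 7.** Let $Y$ be a $\delta_0$-test for $K$ with $O(n)$ columns, and let $Q=2^{pd}$ with $1\le p=O(n)$. Suppose the values $\langle g,y\rangle$, for $y\in Y$, are known within $\eta=\delta_0/(4Q^2)$. In time $\tilde O(npd)$ we can decide whether the order of $g$ modulo $K$ is at most $Q$. If it is, we also obtain this order and all the values exactly.

*Proof.* By (i) and (ii), the order is the least common denominator of the values.

At most one fraction with denominator at most $Q$ lies within $\eta$ of each approximation, and continued fractions find it if it exists. Compute the least common denominator $q$ of these fractions incrementally. If a fraction is missing, or if $q$ exceeds $Q$, then the order exceeds $Q$.

Otherwise $|\langle qg,y\rangle|\le2q\eta<\delta_0$ for all $y$. Thus $qg\in K$, so the true values have denominators at most $Q$. By uniqueness they equal the fractions found. ∎

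## 6. First pass: constructing dual vectors

We divide the indices $n,n-1,\dots,1$ into consecutive blocks and process them in that order. For a block $J$, let $K$ be the subgroup of $G$ generated by the $e_j$ with $j>\max J$, and put
$$K'=K+\sum_{j\in J}\mathbb Ze_j,\qquad t=|J|,\qquad\Delta_J=[K':K].$$
Let $q$ be the exponent of $K'/K$. Then $q\mid\Delta$, and $\prod_J\Delta_J=\Delta$.

We maintain an $n\times3n$ integer matrix $Y$ whose columns form a $\delta_0$-test for $K$. Initially $Y=[I_n\mid0]$, and the zero columns are reserved for later use. The matrix changes only through small updates, at most $3n$ in all by (7) below. Hence $\|Y\|\le1+3n4^d$ throughout.

First compute all rows of $\Theta$ to $O(kd)$ bits by Lemma 3(a), at cost $\tilde O(n^{\omega(1+\kappa)}d)$. Supply them to Lemma 4 in reverse order. A query then approximates the values $\langle e_j,y\rangle$ accurately enough for Lemma 7 with $p=k$. We also keep an explicit copy of $Y$.

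### Step 1: choose the block

Let $j$ be the largest unprocessed index. Query $e_j,e_{j-1},\dots$ in turn and apply Lemma 7. Take the longest interval $J$ ending at $j$ such that $|J|\le k$ and the orders of its generators modulo $K$ have least common multiple at most $2^{kd}$. If this interval is nonempty, call it a *light* block.

Otherwise $e_j$ has order greater than $2^{kd}$ modulo $K$, and we take the *heavy* block $J=\{j\}$. For $p=2k,4k,\dots$, approximate $e_j\Theta$ by Lemma 3(a), multiply by $Y$, and apply Lemma 7. Stop when the order $q$ is found. The last $p$ is less than $2(\log_2q)/d$, so this costs $\tilde O(\mathsf M((\log_2q)/d)\,d)$.

In both cases we know $q$ and a matrix $P\in(\mathbb Z/q)^{t\times3n}$ such that
$$\langle e_j,y\rangle=P_{jy}/q\qquad(j\in J,\ y\in Y).$$
A block makes at most $t+1$ queries, in an order allowed by Lemma 4.

### Step 2: diagonalize the block

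We compute an invertible $t\times t$ matrix $U$ and a $3n\times t$ matrix $C$ over $\mathbb Z/q$, together with $s_1\mid s_2\mid\cdots\mid s_t\mid q$, such that
$$UPC=\operatorname{diag}(q/s_1,\dots,q/s_t)$$
and row $i$ of $UP$ is divisible by $q/s_i$.

To do so, split $P$ into $O(n/t)$ square matrices $P_1,P_2,\dots$, padding with zeros. Put $Q_1=P_1$. For each $i>1$, Fact B gives invertible column operations that turn $[Q_{i-1}\mid P_i]$ into $[Q_i\mid0]$. The last $Q_i$ has the same column span as $P$. Substituting backwards expresses it as $PC_0$, using $O(n/t)$ square products.

Apply Fact B to $PC_0$ and reverse the diagonal. This gives $U$ and $C$. The divisibility of the rows holds because $UP$ and $UPC$ have the same column span. The cost is $\tilde O(nt^{\omega-1}\log2q)$.

Put $b_i=\sum_{j\in J}U_{ij}e_j$. These elements generate $K'$ modulo $K$. Each $\langle b_i,y\rangle$ is a multiple of $1/s_i$, so $s_ib_i\in K$ by the test property.

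Let $c_i$ be column $i$ of $u^{-1}C$, with entries reduced into $[0,s_i)$, and define $z_i=uYc_i$. If $l\le i$, then $s_l\mid s_i$, so this reduction does not affect the pairing with $b_l$. Therefore
$$\langle K,z_i\rangle=0,\qquad\langle b_l,z_i\rangle=0\quad(l<i),\qquad\langle b_i,z_i\rangle=1/s_i.\tag{6}$$

Every element of $K'/K$ can be written as $\sum a_ib_i$ with $0\le a_i<s_i$. If $i$ is the largest index with $a_i\ne0$, then (6) shows that this element pairs with $z_i$ to give $a_i/s_i\ne0$. It follows that $\Delta_J=\prod s_i$, and also:

**Separation property.** An element $g\in K'$ lies in $K$ if and only if $\langle g,z_i\rangle=0$ for $i=1,\dots,t$.

Put $p_i=1+\lceil(\log_2s_i)/d\rceil$ and $w_J=\sum_ip_i$. Then
$$t+\frac{\log_2\Delta_J}{d}\le w_J\le2t+\frac{\log_2\Delta_J}{d},\qquad\sum_Jw_J\le3n.\tag{7}$$

### Step 3: update the test

By (6), we may apply Lemma 6 successively to $(b_i,s_i,z_i)$ for $i=1,\dots,t$. Each application fills two reserved columns. The result is a test for $K'$.

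We first compute only the multipliers $x_y$. For this we keep a table of the residues $s_l\langle b_l,y\rangle\in\mathbb Z/s_l$, where $y$ ranges over the current columns and the $z_i$. The initial table comes from $UP$ and $uUP[c_1\cdots c_t]$ modulo $q$, within the cost of Step 2.

Application $i$ changes only the table rows with $l\ge i$. Its multipliers are at most $ns_i\le ns_l$, so it costs $\tilde O(nw_Jd)$. All $t$ applications cost $\tilde O(nkw_Jd)$.

The combined effect is to add $\sum_i z_iN_i$ to $Y$, where the $N_i$ are known integer rows with $\|N_i\|\le ns_i<2^{p_id}$. Compute the columns $y_i=Yc_i$ by cutting the $c_i$. Each $y_i$ has $O(p_id)$-bit entries. Since $z_i=uy_i$, Lemma 3(b) and (5) realize the change, up to congruence, by $w_J$ small updates.

Pass these updates to Lemma 4, and apply them to the explicit copy of $Y$ in one matrix product. Store $q$ and the columns $z_{i,0}\equiv z_i$ for the second pass.

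Apart from the operations charged to Lemma 4, block $J$ costs
$$\tilde O\big(\mathsf M(w_J)d+nt^{\omega-1}\log2q+nkw_Jd\big).\tag{8}$$

**Lemma 8.** There are at most $3n/k+1$ blocks.

*Proof.* At most $n/k$ blocks have $k$ elements. Let $J$ be any other block except the last, and let $J^+$ be the next block. Either $J$ is heavy, or adding the first generator of $J^+$ would have raised the exponent above $2^{kd}$. In both cases $\Delta_J\Delta_{J^+}>2^{kd}$. The product of these quantities over all such $J$ is at most $\Delta^2\le2^{2nd}$. Hence there are at most $2n/k$ such blocks. ∎

## 7. Second pass: recovering the Hermite form

We now visit the same blocks from left to right and compute the corresponding columns of $H$. On reaching $J$, we know all columns to its left. Define
$$g_i=\sum_{j<\min J}H_{ij}e_j.$$
Since row $i$ of $H$ lies in $L$,
$$g_i\in K',\qquad g_i+\sum_{j\in J}H_{ij}e_j\in K.\tag{9}$$
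We maintain an integer matrix $B$ whose row $i$ is congruent to $ug_i$. It starts at zero and receives at most $3n$ small updates, so its entries have $O(d)$ bits.

The first pass stored $n$ columns $z$, each of norm at most $2^d$. Compute all the $\Theta z$ to $O(kd)$ bits by Lemma 3(a). Supply them, in the order of this pass, to the transposed version of Lemma 4 for the matrix $B$. These two lemmas contribute $\tilde O(n^{\omega(1+\kappa)}d)$ in total. We also keep an explicit copy of $B$.

### Step 1: obtain the pairings

For $g\in K'$, put
$$\chi(g)=\big(q\langle g,z_1\rangle,\dots,q\langle g,z_t\rangle\big)\in(\mathbb Z/q)^t.$$
This is well defined because $qK'\subseteq K$. By the separation property, its kernel is $K$.

For a light block, $q\le2^{kd}$. Query its $t$ columns and round to multiples of $1/q$. This gives every $\chi(ug_i)$, and hence every $\chi(g_i)$. For $j\in J$, obtain $\chi(e_j)$ by rounding entry $j$ of the approximations to the $\Theta z_l$. Outside Lemma 4, this costs $\tilde O(ntkd)$.

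For a heavy block, make the query and discard the answer. Instead compute $\Theta z_1$ to $O(w_Jd)$ bits, multiply by $B$, and round in the same way. This costs $\tilde O(\mathsf M(w_J)d)$.

### Step 2: compute the columns of $H$

Let $I$ be a possibly empty set of at most $t$ indices less than $\min J$. Consider the lattice
$$\Lambda=\Big\{(a,v)\in\mathbb Z^I\times\mathbb Z^J:\ \sum_{i\in I}a_i\chi(g_i)+\sum_{j\in J}v_j\chi(e_j)=0\Big\}.$$
We claim that its basis in Hermite form is
$$\begin{pmatrix}\mathrm{Id}&H_{I,J}\\0&H_{J,J}\end{pmatrix}.\tag{10}$$

The upper rows lie in $\Lambda$ by (9). A vector $(0,v)$ lies in $\Lambda$ exactly when $\sum v_je_j\in K$. Equivalently, $v$ is the restriction to $J$ of a vector of $L$ that vanishes to the left of $J$. Since $H$ is triangular, these restrictions form the row lattice of $H_{J,J}$. Thus (10) is a basis of $\Lambda$. It is in Hermite form because $H$ is.

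To compute (10), apply Fact C to the rows of
$$\begin{pmatrix}q\,\mathrm{Id}&0&0\\ (\chi(g_i))_{i\in I}&\mathrm{Id}&0\\ (\chi(e_j))_{j\in J}&0&\mathrm{Id}\end{pmatrix}.$$
Their lattice contains $q$ times every unit vector. Its vectors whose first $t$ coordinates vanish form $\{0\}\times\Lambda$. Hence (10) is the lower right block of its Hermite form.

Using $O(n/t)$ sets $I$, we obtain all columns of $H$ indexed by $J$ in time $\tilde O(nt^{\omega-1}\log2q)$.

### Step 3: update $B$

We must add $\sum_{j\in J}H_{*,j}\,ue_j$ to $B$, up to congruence of rows. Column $j$ of $H$ has norm $H_{jj}$. Apply the row versions of Lemma 3(b) and (5), with $p_j=1+\lceil(\log_2H_{jj})/d\rceil$.

Since $\prod_{j\in J}H_{jj}=\Delta_J$, this gives at most $2t+(\log_2\Delta_J)/d\le2w_J$ small updates for this block, and at most $3n$ over all blocks. Pass them to Lemma 4 and apply them to the explicit copy of $B$ in one product.

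Thus each block again costs (8). After the last block we know all of $H$.

## 8. Total cost: proof of Theorem 1

The determinant and the precomputation for Lemma 3 cost $\tilde O(n^\omega d)$. The initial approximations and the uses of Lemma 4 in the two passes cost $\tilde O(n^{\omega(1+\kappa)}d)$. It remains to sum (8) over the blocks.

By (7) and Lemma 8,
$$\sum_J\mathsf M(w_J)\le n^{\omega(\kappa)}\sum_J(1+w_J/k)=O(n^{1-\kappa+\omega(\kappa)}).$$

Light blocks have $t\le k$ and $\log_2q\le kd$. Heavy blocks have $t=1$ and $q=\Delta_J$. Therefore
$$\sum_Jnt^{\omega-1}\log2q=O(n^2k^{\omega-1}d).$$

The last term of (8) sums to $O(n^2kd)$, which is no larger. Since $\kappa\le1/\omega$ and $\omega(\kappa)\ge2$,
$$n^2k^{\omega-1}=O(n^{3-\kappa})=O(n^{1-\kappa+\omega(\kappa)}).$$
The total cost is $\tilde O(n^\gamma d)$, and every step is deterministic.

For statement 1, take $\kappa=(\sqrt7-1)/4<4/9$. Then
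$$2+\kappa+\frac1{4(1+\kappa)}=3-\kappa=\frac{13-\sqrt7}{4},$$
and (1) gives the claim.

For statement 2, splitting into square products allows $\omega(1+\kappa)=\omega+\kappa$ and $\omega(\kappa)=2+\kappa(\omega-2)$. Take $\kappa=(3-\omega)/(4-\omega)$. The condition $\kappa\le1/\omega$ is equivalent to $(\omega-2)^2\ge0$, and
$$\omega+\kappa=1-\kappa+\omega(\kappa)=3-\frac{(3-\omega)^2}{4-\omega}.$$
This completes the proof. ∎

Whether the Hermite form can be computed deterministically in time $\tilde O(n^\omega d)$ remains open.

## References

1. S. Birmpilis, G. Labahn, A. Storjohann. A cubic algorithm for computing the Hermite normal form of a nonsingular integer matrix. *ACM Transactions on Algorithms*, 2023. arXiv:2209.10685.
2. S. Birmpilis, G. Labahn, A. Storjohann. Deterministic reduction of integer nonsingular linear system solving to matrix multiplication. *ISSAC 2019*, 58–65.
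3. G. Labahn, A. Storjohann. Computing bases in Hermite normal form of lattices of integer relations. arXiv:2605.07784, 2026.
4. A. Storjohann, G. Labahn. Asymptotically fast computation of Hermite normal forms of integer matrices. *ISSAC 1996*.
5. A. Storjohann. *Algorithms for Matrix Canonical Forms*. Dissertation No. 13922, ETH Zürich, 2000.
6. A. Storjohann. The shifted number system for fast linear algebra on integer matrices. *Journal of Complexity* 21, 2005.
7. J. Reuter. Computing the determinant via the generalized Euclidean algorithm. arXiv:2608.21932, 2026.
8. K.-M. Klein, J. Reuter. Faster lattice basis computation via a natural generalization of the Euclidean algorithm. *STOC 2025*. arXiv:2408.06685.
9. G. Villard. On computing the determinant over a ring. arXiv:2611.07786, 2026.
10. C. Pauderis, A. Storjohann. Deterministic unimodularity certification. *ISSAC 2012*.
11. A. Storjohann, T. Mulders. Fast algorithms for linear algebra modulo $N$. *ESA 1998*.
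12. OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026. See also the exposition by Amanov, van den Berg and Zuiddam, arXiv:2610.30054.
13. P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026, Corollary 1.2.
14. J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*, 3rd edition. Cambridge University Press, 2013.
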